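\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\e}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
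\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title{Edwards--Wilkinson Limit\\ of Warren's Process with Drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We study the stationary version of Warren's interlacing Brownian motions, with an arbitrary drift $\mu$. Its height function is a growth model in the anisotropic KPZ class in $2+1$ dimensions. We prove that the height field, followed along the characteristics and observed at distance $L$ and time $L^2/\sqrt{(2\mu^2+1/2)\log L}$, converges to the Edwards--Wilkinson equation. The dynamics contains no small parameter. This establishes Wolf's Gaussian prediction for a microscopic model, together with the exact logarithmic correction to diffusive scaling.
\end{abstract}

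\section{Introduction}
In this paper we compute the space-time scaling limit of a randomly growing surface. The surface is the height function of an interlacing array,
\begin{equation}\label{inter}
x^n_i\le x^{n-1}_i\le x^n_{i+1},
\end{equation}
which moves by Warren's rule~\cite{War07}: the particles of level $n$ are Brownian motions reflected off those of level $n-1$. Ferrari and Frings~\cite{FF14} gave drifts to the levels and identified the law at a fixed time with the minors of a perturbed GUE matrix. They also obtained the process from the model of~\cite{BF14}, a basic example of anisotropic KPZ (AKPZ) growth.

The exact formulas for these models concern space-like sets of points. They do not say how the surface relaxes along a characteristic line. Wolf~\cite{Wol91} predicted that the large scale dynamics of the AKPZ class is that of the Edwards--Wilkinson equation; see~\cite{Ton18} for a review. We prove this for Warren's process, on a time scale which differs from the diffusive one by an explicit logarithmic factor.

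\subsubsection*{Warren's process on a ring}
To have a translation invariant model we put $N$ particles on each level, on the ring $\R/2\pi N\Z$. Thus $x^n_{i+N}=x^n_i+2\pi N$, and the density is $\varrho=1/2\pi$. Fix $\mu\in\R$. The levels $m,\dots,n$ have the \emph{Gibbs law} if their density on the set \eqref{inter} is proportional to
\begin{equation}\label{gibbs}
\Delta(x^m)\Delta(x^n)\exp\Bigl(\mu\sum_{i=1}^N(x^n_i-x^m_i)\Bigr),\qquad \Delta(x)=\prod_{i<j}\Bigl|\sin\frac{x_i-x_j}{2N}\Bigr|.
\end{equation}
This is a bead model~\cite{Bou09} on the cylinder (compare~\cite{MOW09}), and $\mu$ sets its tilt. Let the lowest level perform circular Dyson Brownian motion with $\beta=2$. Let every other particle be a standard Brownian motion with drift $\mu$, reflected off its two neighbours on the level below. By Lemma~\ref{stat} this defines a process on all levels $n\in\Z$, stationary in time and space. Its height function $h_n(y,\tau)$ has mean zero on the ring and satisfies $\partial_yh_n=\varrho-\sum_i\delta_{x^n_i(\tau)}$.

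\subsubsection*{The scaling limit}
Write $\partial_1,\partial_2$ for the derivatives in $y$ and $n$, and set
\[
\omega=-\mu-\tfrac\I2,\quad \cD=\partial_1+\omega\partial_2,\quad \cL=\cD\bar\cD=(\partial_1-\mu\partial_2)^2+\tfrac14\partial_2^2,\quad \mathbf c=(-\mu,|\omega|^2).
\]
The vector $\mathbf c$ is the characteristic velocity. For $\psi$ on $\R^2$ let
\[
\phi_\tau(\psi)=\sum_{n\in\Z}\int_\R\psi\bigl((y,n)-\mathbf c\tau\bigr)h_n(y,\tau)\,\dx y,\qquad \nu_L=\sqrt{(2\mu^2+\tfrac12)\log L}.
\]
In both theorems $a\in(0,1/100]$ is fixed, $L=N^a$ and $N\to\infty$. The test functions $f$ have Fourier transform in $C_c^\infty(\R^2\setminus\{0\})$, and $f_L=L^{-2}f(\cdot/L)$.

\begin{thm}\label{thm1}
For every $\mu\in\R$, the process $(t,f)\mapsto\phi_{tL^2/\nu_L}(f_L)$ converges in finite-dimensional distributions to the stationary solution of
\[
\partial_t\mathfrak h=\cL\mathfrak h+\pi^{-1/2}\xi,
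\]
with $\xi$ a space-time white noise on $\R\times\R^2$. This is the centred Gaussian process with covariance $\E[\mathfrak h_t(f)\mathfrak h_0(g)]=\frac1{2\pi}\int f\,(-\cL)^{-1}\e^{|t|\cL}g$.
\end{thm}

The same constant governs the growth of the variance at shorter times.

\begin{thm}\label{thm2}
For $t=L^2/(\log L)^2$,
\[
\E\bigl[(\phi_t(f_L)-\phi_0(f_L))^2\bigr]=(1+o(1))\,\frac{\nu_L\,t}{\pi}\int f_L^2 .
\]
\end{thm}

\begin{rem}\normalfont
We do not prove tightness in time. We also do not treat the process on the Gelfand--Tsetlin cone started from the origin, since the proof uses exact translation invariance. The bound $a\le1/100$ is only for convenience.
\end{rem}

\subsubsection*{Earlier work}
For microscopic AKPZ models, Gaussian free field fluctuations along space-like paths are proved in~\cite{BF14}, and logarithmic bounds for the stationary process in~\cite{Ton17}. The stochastic heat equation appears in~\cite{BCT17,BCF18}, after a limit of parameters that makes the dynamics linear. For the regularized AKPZ equation, Cannizzaro, Erhard and Toninelli proved that the diffusivity grows like $\sqrt{\log t}$, in a Tauberian sense and up to powers of $\log\log t$~\cite{CET23a}. They obtained a Gaussian limit when the coupling is sent to zero~\cite{CET23b}.

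At fixed coupling in the critical dimension, Gaussian limits are known for stochastic Burgers equations~\cite{CMT25,CKM26} and, by recent work of Moulard~\cite{Mou26}, for two-dimensional ASEP. These systems belong to another class, with diffusivity $(\log t)^{2/3}$, and their invariant measures have an exact chaos decomposition. The measure \eqref{gibbs} has hard constraints and long range correlations. A reversible dynamics for the bead model is constructed in~\cite{CGT26}, where its scaling limit is left open. To our knowledge, Theorem~\ref{thm1} is the first scaling limit along characteristics for a microscopic AKPZ model at fixed coupling.

\subsubsection*{Outline}
In Section~\ref{secBG} we write the reflection terms as the AKPZ nonlinearity plus an explicit divergence. This is a second order Boltzmann--Gibbs principle in the spirit of~\cite{GJ14}. In Section~\ref{secLR} we replace the divergence by a viscosity $D(\lambda)$ depending on the scale $\lambda$. This plays the role of the fluctuation-dissipation equation of~\cite{LY97}. The error at scale $\lambda$ involves only a narrow spectral band, so it becomes small after averaging over $\lambda$. In Section~\ref{secRG} we prove an integrated form of the flow $\dx D^2=2|\omega|^2\dx\log\lambda$ and deduce the theorems. Flows of this form appear in~\cite{CET23b} and, for diffusion in a random drift, in~\cite{ABK24}. We also use Nash's method~\cite{Nas58}, a domination argument modelled on Newman's inequality~\cite{New80}, and the Helffer--Sj\"ostrand approach to gradient fields~\cite{NS97}. The results that we quote are listed in the appendix.

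\section{Model and measure}

\subsection{Stationarity}
\begin{lem}\label{stat}
The dynamics preserves the Gibbs law, and under this law each level is a stationary circular Dyson Brownian motion.
\end{lem}
\begin{proof}
We obtain Warren's duality~\cite{War07} from a discrete model, as in~\cite{GS15}. Take a lower level $x$ on $\eta\Z$ and an upper level $y$ on $\eta(\Z+\frac12)$. In the first chain each $x_i$ jumps by $\pm\eta$ at rate $1$ and pushes an adjacent $y_j$; the chain is killed if the push is impossible. Each $y_j$ jumps by $\pm\eta$ at rate $\e^{\pm\mu\eta}$ unless it is blocked. In the second chain $x$ and $y$ exchange roles and $\mu$ becomes $-\mu$. The two generators are adjoint for the weight $\e^{\mu\sum(y_i-x_i)}$. Indeed, free jumps satisfy detailed balance, the reverse of a push is a push, and an adjacent pair suppresses the same rate in both chains.

By Donsker's theorem and (A1), the duality passes to the Brownian systems, killed when two pushing particles meet. Take Doob transforms by $\Delta(x)$ and $\Delta(y)$ respectively. We get two conservative processes in duality for \eqref{gibbs}. So \eqref{gibbs} is invariant for two levels, and in reversed time $y$ is an autonomous Dyson Brownian motion. In particular $x(t)$ is independent of $y[0,t]$ given $y(t)$. The path of a level depends on the lower ones only through the path of the level just below. By induction, given $x^n(t)$ the lower levels at time $t$ are independent of $x^n[0,t]$ and have the Gibbs law.
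\end{proof}

\subsection{Conventions}
Put $s=\log N$ and $M=\exp((\log s)^2)$. We write $X\prec Y$ if $|X|\le s^CY$ outside an event of probability $O(N^{-A})$ for every $A$. We ignore such events, as the quantities that they multiply have moments bounded by powers of $N$. Each level is a CUE spectrum, so $\sup|h_n|\prec1$ by (A2). We call this \emph{rigidity}.

Fix a small $\eps>0$, and write $X\lessapprox Y$ for $X\le s^{O(\eps)}Y$. Next fix a large $p=p(\eps)$; only moments of order $O(p)$ are used. Finally fix $\gamma>0$ small in terms of $p$. Until Section~\ref{secproof}, $L$ is any number in $[\exp(s^{0.9}),N^{1/50}]$, so that $s^C\ll M^c\ll L^{c'}$. We work in the slab $|n|\le N^{1/10}$, with test functions centred within $O(N^{1/25})$ of the origin.

A function $\psi$ has \emph{scale $L^{1\pm\delta}$} if $|\partial^\alpha\psi(x)|\lesssim L^{-(1-\delta)|\alpha|}(1+|x-x_0|/L^{1+\delta})^{-A}$ for all $\alpha$ and $A$. The class $\cT$ consists of the functions of scale $L^{1\pm o(1)}$ with frequencies $|k|\le L^{-1+o(1)}$. On the cylinder, $\int$ means $\sum_n\int\dx y$. Thus $\phi(\psi)=\int\psi h$. We always remove from $\psi$ its mean on each level, which is $O(L^{1+\delta}/N)$ and does not affect $\phi(\psi)$.

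We identify a particle with the point $v=(x^n_i,n)$. A \emph{vector field} $\Xi=(\Xi_v)$ is a random family indexed by the particles, and $\nabla$ is the gradient in their positions. For instance $\nabla\phi(\psi)=(\psi(v))_v$. Let $\la\Xi,\Xi'\ra=\sum_v\Xi_v\Xi'_v$ and $\|\Xi\|^2=\E\la\Xi,\Xi\ra$, so that $\|\psi\|^2=\varrho\int\psi^2$. Summing over unit intervals $C$ of the levels, let
\[
\|\Xi\|_{(p)}^2=\sum_C\Bigl\|\sum_{v\in C}\Xi_v^2\Bigr\|_{L^{p/2}}.
\]
For stationary quantities attached to a particle $v$, expectations include an average over $v$ on its level.

We regard random variables as functionals $W\mapsto\E[WX]$ on Lipschitz functions of the configuration. Define $\nabla^*\Xi$ as the functional $W\mapsto\E\la\nabla W,\Xi\ra$. A functional has \emph{size} at most $\delta$ if it equals $\nabla^*\Xi+X$ with $L^{-1}\|\Xi\|+\|X\|\le\delta$. We write $\simeq$ for equality up to size $L^{-c}$, for some $c>0$. Functionals are multiplied by smooth functions $P$ using $P\,\nabla^*\Xi=\nabla^*(P\Xi)+\la\nabla P,\Xi\ra$.

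\subsection{From one level to the next}
The following is the periodic form of the description in~\cite{NV21}. Let $y=x^n$, $x=x^{n-1}$ and $\alpha=N^{-1}\sum(x_i-y_i)$. Then
\[
\prod_i\frac{\sin\frac{z-x_i}{2N}}{\sin\frac{z-y_i}{2N}}=\cos\frac\alpha2-\sin\frac\alpha2\sum_id_i\cot\frac{z-y_i}{2N}
\]
with $d$ in the unit simplex. By Cauchy's determinant, $\Delta(x)\Delta(y)^{-1}\dx x$ is a constant multiple of $\sin^{N-1}(\alpha/2)\,\dx\alpha\,\dx d$. So the laws \eqref{gibbs} are consistent. Moreover, with $\kappa(z)=\frac1{2N}\cot\frac z{2N}$, level $n-1$ is the zero set of
\[
\Phi_n(z)=\sum_ie_i\,\kappa(z-y_i)-\tfrac12\bar e\cot\tfrac\alpha2 .
\]
Here the $e_i$ are i.i.d.\ standard exponentials with average $\bar e$, and $\frac12\cot\frac\alpha2=\mu+O_\prec(N^{-1/2})$. The $e_i$ and $\alpha$ are independent of each other and of the levels $\ge n$. A vector field which involves $\bar e$ may be replaced by its conditional expectation given the particles.

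For $\eta=\Im z\ge s^C$ let $\Theta_z(y)=\kappa(z-y)+\frac\I{2N}$. Denote by $u_\pm$ the parts of a function $u$ with positive and negative frequency in $y$. Then $\Theta_z$ has negative frequencies, and $\int\Theta_zu\,\dx y=-2\pi\I\,u_+(z)$. Put
\[
S_n=\sum_i\Theta_z(y_i)\prec\frac1\eta,\quad Z_n=\sum_i(e_i-1)\Theta_z(y_i)\prec\frac1{\sqrt\eta},\quad \delta_n=\int\Theta_z(h_n-h_{n-1})\dx y .
\]
The sum and the product forms of $\Phi_n$ give
\begin{equation}\label{Phi}
\Phi_n(z)=\omega+S_n(z)+Z_n(z)=\omega\,\e^{\delta_n(z)}.
\end{equation}
Here we wrote $\omega$ for $\Phi_n(\I\infty)=\omega+O_\prec(N^{-1/2})$; the difference is negligible everywhere below. As $n$ decreases, the $Z_n$ are martingale differences. Hence
\begin{equation}\label{sumdelta}
\sum_n\theta(n)\delta_n(z)\prec\|\theta\|_2\,\eta^{-1/2}+\|\theta\|_1\,\eta^{-1}.
\end{equation}

Symmetrically, $y$ is the zero set of $\Psi=-1/\Phi_n=\sum_k\tilde e_k\kappa(\cdot-x_k)+\mathrm{const}$, with $\tilde e_k>0$. Up to a common factor, the coefficients of $\Psi$ are independent of the levels $\le n-1$. Holding them fixed,
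\[
Q_n(i,k):=\frac{\partial y_i}{\partial x_k}=e_i\,\tilde e_k\,|\kappa'(y_i-x_k)| .
\]
This matrix is doubly stochastic, because $\Psi'(y_i)=-1/e_i$ and $\Phi_n'(x_k)=-1/\tilde e_k$. For a vector field $\sigma$, with restriction $\sigma_m$ to level $m$, define
\[
(\bQ\sigma)_n=\sum_{m\le n}Q_n\cdots Q_{m+1}\,\sigma_m .
\]

\subsection{It\^o's formula and integration by parts}
An \emph{edge} $e$ is one of the inequalities \eqref{inter}. It has a gap $d_e\ge0$ and an upper particle $v_e$. Its sign $\varsigma_e$ is $+1$ if $v_e$ is on the right and $-1$ otherwise. The push received by $v_e$ at $e$ is half the local time of $d_e$. Times at which two gaps vanish carry no push: a positive combination of two gaps is below $\eta$ with probability $O(\eta^2)$, so it has no local time at zero. By the occupation formula, the reflections therefore contribute to $\phi(\psi)$ the drift
\[
J(\psi)=\sum_e\varsigma_e\,\psi(v_e)\,\delta(d_e),
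\]
a measure carried by the faces of the state space. With $\cA=|\omega|^2\partial_2-2\mu\partial_1$, the total drift of $\phi_\tau(\psi)$ is
\[
\cB(\psi)=\tfrac12\phi(\partial_1^2\psi)+J(\psi)-\phi(\cA\psi).
\]
It\^o's rule then defines the drift $\cB G$ of any smooth function $G_\tau$ of such statistics.

For fixed noise, the map $x(0)\mapsto x(t)$ is increasing and commutes with rotations, by (A1). Its Jacobian $\Gamma_t(v,u)=\partial x_v(t)/\partial x_u(0)$ is thus a stochastic matrix, and the semigroup satisfies $\nabla P_tF=\E[\Gamma_t^\top\nabla F(x(t))\mid x(0)]$. Let $w_\tau=P_{T-\tau}W$. By the Clark--Ocone formula, $\dx w_\tau=\la\nabla w_\tau,\dx B\ra$ along the process. Consequently $\int_0^T\|\nabla w_\tau\|^2\dx\tau\le\Var W$, and
\begin{equation}\label{master}
\E[W(G_T-G_0)]=\int_0^T\Bigl(\E\la\nabla w_\tau,\nabla G_\tau\ra+\cB G_\tau(w_\tau)\Bigr)\dx\tau .
\end{equation}

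\begin{lem}\label{ibp}
Let $\Theta$ and $f$ be smooth functions vanishing near the boundary of the slab, with restrictions $\Theta_n$ and $f_n$ to level $n$. Then
\begin{align}
\nabla^*\Theta&=-\phi(\partial_1^2\Theta)-J(\Theta_n-\Theta_{n-1}),\label{ibp1}\\
\nabla^*\bQ f&=-J(f)-\Lambda(f),\label{ibp2}
\end{align}
where $\Lambda$ is linear in $f$ and, for $f$ of negative frequency,
\begin{equation}\label{Lambda}
\Lambda(f)=\phi\bigl(-\bar\omega\partial_1f+\tfrac12\partial_1^2f\bigr)-\I\pi\int f\,(\partial_1h_+)^2 .
\end{equation}
In \eqref{ibp2}, $f_n$ may depend on the levels below $n$. Finally,
\begin{equation}\label{QTheta}
(Q_n\Theta_z)(y_i)=\Theta_z(y_i)-e_i\,\Theta_z'(y_i)/\Phi_n(z).
\end{equation}
\end{lem}
\begin{proof}
Formula \eqref{ibp1} is the divergence theorem. For \eqref{ibp2} let $f$ live on level $n$. The field $\bQ f$ moves the higher levels so that their coefficients stay fixed. So $\E\la\nabla W,\bQ f\ra=\E\la\nabla\bar W,f\ra$, where $\bar W$ is the conditional expectation given the levels $\le n$. Integrating by parts against $\Delta(y)\e^{\mu\sum y_i}$ gives \eqref{ibp2} with
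\[
\Lambda(f)=\sum_i\Bigl(f'(y_i)+\mu f(y_i)+f(y_i)\sum_{j\ne i}\kappa(y_i-y_j)\Bigr).
\]
The addition formula for the cotangent yields $\Lambda(\Theta_z)=-\bar\omega S_n+\frac12S_n^2+\frac12\sum\Theta_z'(y_i)$. This is \eqref{Lambda}, since $S_n=2\pi\I\,\partial_1h_+(z)$.

For \eqref{QTheta}, move each $x_k$ with velocity $\Theta_z(x_k)$ and let $\dot\Psi$ be the resulting derivative of $\Psi$. The periodic function $\dot\Psi+(\Theta_z\Psi)'-\Psi(z)\Theta_z'$ has no poles and vanishes at $\pm\I\infty$, so it is zero. Evaluate it at $y_i$ and use $\dot y_i=-\dot\Psi(y_i)/\Psi'(y_i)$.
\end{proof}

\section{The AKPZ nonlinearity}\label{secBG}
For $k\in\R^2$ put $\sk=k_1+\omega k_2$, so that $\cL$ has symbol $-|\sk|^2$. Fix a smooth cutoff $\vartheta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\ell=L^{1-4\gamma}$, let $h^\ell$ be $h$ filtered by $\vartheta(\ell|\sk|)$, and define
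\[
\cN(\psi)=2\pi\int\psi\,\Re\bigl(\bar\omega\,(\cD h^\ell)^2\bigr).
\]

\begin{prop}\label{BG}
There is a stationary field $U$ with $\|U_v\|_{L^p}\lesssim\sqrt{\log L}$ such that, for $\psi\in\cT$,
\[
\cB(\psi)\simeq\nabla^*\bigl(\psi(U-\tfrac12)\bigr)+\cN(\psi)\qquad\text{and}\qquad L^{-2}\la\psi,U\ra\simeq0 .
\]
\end{prop}

\subsection{Products of the matrices $Q_n$}
For $v$ on level $n$, let $q^r$ be row $v$ of $Q_n\cdots Q_{n-r+1}$. It is a probability vector on level $n-r$ and depends only on the levels $\ge n-r$. Let $\mathsf P_b$ be the periodic Poisson kernel of width $b$, and $q^{r,b}(y)=2\pi\sum_uq^r_u\mathsf P_b(y-x_u)$. We write $|\cdot|$ for the $\ell^2$ norm on a level.

\begin{lem}\label{nash}
Let $1\le r,R\le N^{1/10}$ and $b\ge L^{1/3}$.
\begin{itemize}
\item[(i)] $\E|q^r|^{2j}\lesssim_jr^{-j}$ for every $j$.
\item[(ii)] $q^{r+1,b}=(1+O_\prec(1/b))\,q^{r,b}$.
\item[(iii)] $\sum_{R\le r\le2R}\E|q^r-q^{r,b}|^2\le s^C(b/R+b^{-2})$.
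\end{itemize}
\end{lem}
\begin{proof}
Part (ii) follows from \eqref{QTheta}, since $|\Theta'_{y+\I b}|\lesssim\mathsf P_b(y-\cdot)/b$.

For the rest let $b\ge1$ be arbitrary, and write $q=q^r$, $q'=q^{r+1}$. Double stochasticity gives
\[
|q|^2-|q'|^2=\sum_iD_i,\qquad D_i=\sum_kQ(i,k)(q_i-q'_k)^2 .
\]
If $|y_i-y_j|\le b$, then $|\kappa'(y_i-x_k)|$ and $|\kappa'(y_j-x_k)|$ are both at least $c\,\mathsf P_b(y_i-x_k)/b$. Hence
\[
D_i+D_j\gtrsim\min(e_i,e_j)\,(q_i-q_j)^2\,|\Im\Psi(y_i+\I b)|/b .
\]
Call $i$ regular if two conditions hold. First, the numbers of particles within $b$ and within $2b$ of $y_i$ are within a factor $2$ of their means. Second, $|\Phi(y_i+\I b)-\omega|\le\frac14$ with conditional probability at least $0.99$ given the level. By (A2) and \eqref{Phi}, the expected fraction of irregular particles is $O(b^{-A})$. The $e_i$ are independent of $q$, so
\begin{equation}\label{dirichlet}
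\E\bigl[|q|^2-|q'|^2\bigm|\text{levels}\ge n-r\bigr]\gtrsim b^{-2}\sum_{i\text{ regular}}\ \sum_{|y_j-y_i|\le b}(q_i-q_j)^2 .
\end{equation}
The right side is at least $cb^{-1}(|q|^2-C/b-m)$, where $m$ is the mass of $q$ on irregular particles. By double stochasticity $\E m=O(b^{-A})$. Multiply by $|q|^{2j-2}$ and use Young's inequality:
\[
\E|q'|^{2j}\le(1-c/b)\,\E|q|^{2j}+C_jb^{-j-1}.
\]
Taking $b=c_jr$ with $c_j$ small, we get (i) by induction on $r$.

At scales above $L^{1/3}$ all particles are regular. Apply \eqref{dirichlet} at the dyadic scales between $b$ and $N$, and use $2\pi\sum_j\mathsf P_b(y-y_j)=1+O_\prec(1/b)$. This bounds $\E|q-q^{r,b}|^2$ by $s^C\,\E[b(|q|^2-|q'|^2)+b^{-2}|q|^2]$. Summing over $r$ gives (iii).
\end{proof}

By stationarity, the columns of $\bQ$ have the same mean square norm as its rows, which is $O(s)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{Ql1}
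\|\bQ\sigma\|\le s^C\int\sigma^*\qquad\text{if }\sigma\prec\sigma^*\text{ and }\sigma^*\text{ is deterministic}.
\end{equation}

\subsection{An exact identity and the Gaussian calculus}
Call $\psi$ \emph{elementary} if $\psi(y,n)=L\eta\,\theta(n)\Theta_z'(y)$, where $\eta=\Im z\ge L^{1-O(\gamma)}$ and $\theta$ has scale $L^{1\pm O(\gamma)}$. A function with frequencies in $[-1/\eta_0,0)$ is an integral of the $\Theta_z$ over $\Im z=\eta_0$, and $\Theta_z=\I\int_0^\infty\Theta'_{z+\I t}\dx t$. So every function of scale $L^{1\pm O(\gamma)}$ is a superposition of elementary functions and their conjugates, of total weight $L^{O(\gamma)}$. There is a high frequency remainder $O(L^{-100})$, which \eqref{ibp2} and \eqref{Ql1} allow us to ignore. For $\psi\in\cT$ each $O(\gamma)$ becomes $o(1)$.

For elementary $\psi$, define $\Theta$ and $f$, of negative frequency, by
\[
\partial_1\Theta_{n-1}=-\omega\psi_n,\qquad f_n=\Theta_n-\Theta_{n-1}-\psi_n .
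\]
Let $\psi^*$ be the envelope of $\psi$ obtained by replacing $\theta$ by a slowly varying majorant and $\Theta_z'$ by $|z-y|^{-2}$.

\begin{lem}\label{exact}
Let $\sigma_u=\psi(u)\bigl(\omega e_u/\Phi_n(z)-1\bigr)$ for $u$ on level $n$. Then
\[
J(\psi)=\nabla^*\bQ\sigma+\phi\Bigl(\cA\psi+\tfrac12\bigl(|\omega|^2\partial_2^2+\omega\partial_1\partial_2-\partial_1^2\bigr)\psi\Bigr)-\I\pi\!\int\! f(\partial_1h_+)^2+O_\prec(L^{-1+O(\gamma)}).
\]
For any $\psi$ of scale $L^{1\pm O(\gamma)}$, the functional $J(\psi)-\phi(\cA\psi)$ has size at most $L^{1/2+O(\gamma)}$.
\end{lem}
\begin{proof}
By \eqref{QTheta}, $\Theta_n=Q_n\Theta_{n-1}+f_n-\sigma_n$. That is, $\bQ\sigma=\bQ f-\Theta$. Lemma~\ref{ibp} gives
\[
J(\psi)=\nabla^*\bQ\sigma+\Lambda(f)-\phi(\partial_1^2\Theta).
\]
Insert \eqref{Lambda} and expand the differences in $n$ to second order. Rigidity bounds the remainder. It also bounds the second order linear term and the quadratic term by $L^{O(\gamma)}$. Finally write
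\begin{equation}\label{split}
\sigma=\psi(e-1)+\sigma',\qquad\sigma'=\psi\,e\,(\e^{-\delta_n(z)}-1)\prec\psi^*\eta^{-1/2}.
\end{equation}
Orthogonality gives $\|\bQ(\psi(e-1))\|^2\lesssim s\|\psi\|^2$, and \eqref{Ql1} gives $\|\bQ\sigma'\|\le L^{3/2+O(\gamma)}$.
\end{proof}

Apply the last statement to $\psi=\Theta_n-\Theta_{n-1}$ in \eqref{ibp1}, and note that $\partial_1^2+\cA\partial_2=\cL$. For $g$ of scale $L^{1\pm O(\gamma)}$ we obtain
\begin{equation}\label{stein}
\nabla^*g+\phi(\cL g)\quad\text{has size at most }L^{-1/2+O(\gamma)}.
\end{equation}
This is the integration by parts formula of the Gaussian field on $\R^2$ with spectral density $\varrho/|\sk|^2$. For that field, $\cS=\nabla^*\nabla$ multiplies a chaos kernel by the sum of the $|\sk|^2$ of its arguments. We write $\|P\|_{-1}^2=\E[P\,\cS^{-1}P]$ for the Gaussian norm. A centred quadratic form with kernel $\hat\psi(-k-k')\,\fr(k,k')$ satisfies
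\begin{equation}\label{Hminus}
\|P\|_{-1}^2\lesssim\iint|\hat\psi(-k-k')|^2\frac{|\fr(k,k')|^2}{|k|^2|k'|^2(|k|^2+|k'|^2)}\,\dx k\,\dx k' .
\end{equation}

Let $\cP$ consist of superpositions, of total weight $L^{O(\gamma)}$, of products of boundedly many variables $L^{-2}\phi(g)$. Here $g$ has scale $L^{1\pm O(\gamma)}$ and $\hat g$ vanishes for $|k|\le L^{-1-O(\gamma)}$. A \emph{polynomial field} is such a superposition of fields $Pg$ with $P\in\cP$.

\begin{lem}\label{gauss}
Expectations of elements of $\cP$ agree with the Gaussian ones up to $L^{-1/3}$. For a polynomial field $\Xi$, the functional $\nabla^*\Xi$ equals its Gaussian expression up to $\simeq$. If $P\in\cP$ has Gaussian mean zero, then
\[
P\simeq\nabla^*\Xi,\qquad\|\Xi\|_{(p)}\lesssim\|P\|_{-1}+L^{1-c},
\]
for a polynomial field $\Xi$.
\end{lem}
\begin{proof}
Each $g$ as above is $\cL$ of a function of the same type. By rigidity, $\la g,g'\ra=\varrho\int gg'+O_\prec(L^{1+O(\gamma)})$. So \eqref{stein} gives Wick's recursion up to $L^{-1/2+O(\gamma)}$. With the product rule it also gives the second claim. For the third take $\Xi=\nabla\cS^{-1}P$, computed in the Gaussian calculus. It is a polynomial field, because the symbol of $\cS^{-1}$ is smooth on the support of the kernels. Now apply the first claim and Gaussian hypercontractivity at each point.
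\end{proof}
By rigidity, deleting the frequencies below $L^{-1-C\gamma}$ changes $\cN(\psi)$ negligibly. We therefore treat it as an element of $\cP$.

\subsection{Proof of Proposition~\ref{BG}}
Let $\psi$ be one of the elementary components of a function in $\cT$, so that $\int\psi^*\le L^{2+o(1)}$. Let $\chi=\ell^{-2}\chi_0(\cdot/\ell)$, where $\chi_0\ge0$ is a smooth bump of integral one \emph{supported in the upper half-plane}. Put $(\chi\sigma)(x)=2\pi\sum_u\chi(x-u)\sigma_u$. We treat $\sigma-\chi\sigma$ and $\chi\sigma$ separately.

\paragraph{Step 1: the rough part.}
We have $(\bQ(\sigma-\chi\sigma))_v=\sum_uK(v,u)\sigma_u$. On level $n-r$ the row $K(v,\cdot)$ is
\[
K^r_u=q^r_u-2\pi\sum_{r'<r}\sum_{u'}q^{r'}_{u'}\chi(u'-u).
\]
It depends only on the levels $\ge n-r$, so sums over levels have a martingale structure. Set $\ell'=L^{1-2\gamma}$ and $\ell''=L^{1-\gamma/2}$. We claim that
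\begin{equation}\label{Kbounds}
\sum_{r>\ell'}\E|K^r|^2\le L^{-\gamma/2},\qquad\sum_{r\le\ell'}\E\sum_{|u-v|>\ell''}(K_u^r)^2\le L^{-\gamma/3}.
\end{equation}
For $r\in[R,2R]$ with $R\ge L^{1/2}$, take $b=RL^{-\gamma}$. By Lemma~\ref{nash}(iii) we may replace $q^r$ by $q^{r,b}$, at a total cost $s^CL^{-\gamma}$. If $r>\ell'$, part (ii) shows that the two terms of $K^r$ then cancel up to a relative error $O_\prec(\ell/b)$. This proves the first bound. Part (ii) with width $\ell''$, evaluated at $x_v$, shows that the mass of $q^r$ beyond distance $\ell''$ is $O_\prec(r/\ell'')$. For $r\le L^{1/2}$ the square of this is small enough. For larger $r$ we multiply it by $\sup q^{r,b}\lesssim1/b$. The sum is at most $s^C\ell'L^\gamma/\ell''$, which proves the second bound.

Define
\[
U'_v=\sum_{r\le\ell'}\sum_uK^r_u(e_u-1).
\]
Burkholder's inequality and Lemma~\ref{nash}(i) give $\|U'_v\|_{L^p}\lesssim\sqrt{\log L}$. For each $r$, the matrix $K^r$ has operator norm $O(1)$ between the two levels. So orthogonality gives $\|\la\psi,U'\ra\|\lesssim\ell'\|\psi\|\le L^{2-\gamma}$. Orthogonality and \eqref{Kbounds} also give $\|K(\psi(e-1))-\psi U'\|\le L^{1-c}$.

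It remains to bound $K\sigma'$. By \eqref{Phi}, the conditional mean of $\sigma'_u$ given the levels at or above $u$ is $O_\prec(\psi^*/\eta)$. Its contribution is at most $L^{1-c}$: for $r>\ell'$ use \eqref{Kbounds} as in \eqref{Ql1}, and for $r\le\ell'$ use the operator norm. What is left is orthogonal across levels and is $O_\prec(\psi^*\eta^{-1/2})$. A level with $r>\ell'$ contributes to the variance at $v$ at most
\[
s^C\eta^{-1}\,\E\Bigl(\sum_u|K^r_u|\psi^*(u)\Bigr)^2\le L^{o(1)}\,\E\sum_u(K^r_u)^2\psi^*(u),
\]
and the total is $L^{2-c}$. The levels with $r\le\ell'$ contribute $O(\ell'\|\sigma'\|^2)\le L^{2-c}$. We have shown that
\begin{equation}\label{rough}
\nabla^*\bQ(\sigma-\chi\sigma)\simeq\nabla^*(\psi U').
\end{equation}

\paragraph{Step 2: the smooth part.}
Suppose first that $\eta\ge L^{1+10\gamma}$. Then $\|\psi\|\le L^{1-4\gamma}$, and averaging martingale differences over $\ell$ levels gives $\chi\sigma'\prec\psi^*(\eta\ell)^{-1/2}$. So $\nabla^*\bQ\chi\sigma\simeq0$. The quadratic term of Lemma~\ref{exact} is $O_\prec(L^{1+o(1)}/\eta)$, and $\phi(\partial_1\partial_j\psi)\simeq0$. The sum of these components has norm at most $L^{1-4\gamma}$, so its contribution to $\cN$ is negligible by \eqref{Hminus} and Lemma~\ref{gauss}. For these components the proposition thus follows from \eqref{rough} and \eqref{stein}.

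Now let $\eta\le L^{1+10\gamma}$. Put $\zeta=\cD h_++\bar\cD h_-$, with $\partial_2h=h_n-h_{n-1}$. By \eqref{Phi}, for $\Im z'=L^{1+O(\gamma)}$,
\[
Z_n(z')=\int\Theta_{z'}\zeta\,\dx y+\frac{Z_n(z')^2}{2\omega}+O_\prec(L^{-3/2+O(\gamma)}),
\]
\[
\sigma'_u=\psi(u)\Bigl(-\delta_n(z)-\frac{(e_u-1)Z_n(z)}{\omega}+\frac{e_uZ_n(z)^2}{2\omega^2}\Bigr)+O_\prec(\psi^*\eta^{-3/2}).
\]
The conditional mean of $Z_n^2$ is $\sum_i\Theta_z(y_i)^2\prec\eta^{-2}$. That of $(e_u-1)Z_n(z)$ is $\Theta_z(x_u)$, and $\psi\Theta_z=\frac12\partial_1\psi+O(\psi^*/N)$. After summation against $\chi$ within a level, the centred quadratic terms are martingale differences of relative size $L^{-1+O(\gamma)}$. Averaging them over $\ell$ levels gains a factor $\ell^{-1/2}$. Writing $\chi(x-\cdot)\psi$ as a superposition of the $\Theta_{z'}$ and their conjugates, we find
\[
\chi\sigma=\tilde f+O_\prec(L^{-3/2+O(\gamma)}\psi^*),\qquad\tilde f=\chi*\Bigl(2\pi\zeta\psi-\psi\,\delta(z)-\frac{\partial_1\psi}{2\omega}\Bigr).
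\]
The error is negligible by \eqref{Ql1}. Since $\tilde f_n$ depends only on the levels below $n$, formula \eqref{ibp2} gives $\nabla^*\bQ\tilde f=-J(\tilde f)-\Lambda(\tilde f)$. Now $\tilde f$ is a superposition of bumps of scale $\ell$, whose coefficients are affine in $h$ and $O_\prec(L^{-1+O(\gamma)})$. Apply the last statement of Lemma~\ref{exact} and \eqref{Lambda} to each bump. We obtain
\begin{equation}\label{smooth}
\nabla^*\bQ\chi\sigma\simeq\int\tilde f\,Y,\qquad Y=\omega\bar\cD h_++\bar\omega\cD h_- .
\end{equation}

\paragraph{Step 3: the linear terms.}
The deterministic part of $\tilde f$ contributes $\frac12\phi(\bar\cD\partial_1\psi)$ to \eqref{smooth}. Add the second order term of Lemma~\ref{exact} and the It\^o term $\frac12\phi(\partial_1^2\psi)$. The sum is $\frac12\phi(\cL\psi)\simeq-\frac12\nabla^*\psi$.

\paragraph{Step 4: the quadratic terms.}
These add up to
\[
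\cN^\chi=\int\chi*(2\pi\zeta\psi)\,Y-\int\chi*(\psi\,\delta(z))\,Y-\I\pi\int f\,(\partial_1h_+)^2 .
\]
First omit $\chi$ and write $u=\cD h$, $\bar u=\bar\cD h$. We have
\[
\psi\,\delta(z)=-\frac{\partial_1(\Theta\delta)_-}{\omega},\quad\delta=2\pi(u_+-\bar u_+),\quad f=\frac{\cD\Theta}{\omega},\quad\partial_1h=\I(\omega\bar u-\bar\omega u),
\]
to leading order. As $\psi$ has negative frequency, the first term equals
\[
2\pi\int\psi\,(\omega u_+\bar u_++\bar\omega u_+u_-+\omega\bar u_+\bar u_-).
\]
After integration by parts, the other two add up to
\[
\int\Theta\,\partial_1\Bigl(-2\pi u_+\bar u_++\pi\frac{\bar\omega}{\omega}u_+^2+\pi\bar u_+^2\Bigr)=\pi\int\psi\,(-2\omega u_+\bar u_++\bar\omega u_+^2+\omega\bar u_+^2).
\]
The total is $\pi\int\psi(\bar\omega u^2+\omega\bar u^2)$, which is $\cN(\psi)$ without its cutoff.

Now sum over the elementary components. Each of the three terms has a kernel $\hat\psi(-k-k')\,O(|k||k'|)$. So the kernel $\fr$ of $\cN^\chi-\cN$ obeys
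\[
|\fr(k,k')|\lesssim|k||k'|\min(t,1/t),\qquad t=\ell(|k|+|k'|).
\]
The region $k_1k_1'>0$ lies in the strip $|k_1|\le L^{-1+o(1)}$ and contributes $L^{2-c}$ to \eqref{Hminus}. For $k_1k_1'<0$ only the first term is present. There $\fr$ is smooth and independent of $\psi$, and replacing $\fr(k,k')$ by $\fr(k,-k)|\sk'|^2/|\sk|^2$ also costs $L^{2-c}$. The new kernel is that of the Gaussian divergence of $\psi U''$, where $U''$ is the image of $h$ under the multiplier $\fr(k,-k)/|\sk|^2$. The field $U''$ has variance $O(1)$.

To apply Lemma~\ref{gauss} we must pass to $\cP$. The form $\cN^\chi$ is a superposition, of weight $L^{O(\gamma)}$, of products of two factors built from $\sum_n\theta(n)\delta_n(z')$ and $S_n(z')$. Delete the frequencies $|k_1|\le L^{-1-C\gamma}$ from each factor, average $S_n$ over $L^{1-C\gamma}$ consecutive levels, and cut the tails of $\psi$ at distance $L^{1+C\gamma}$. For large $C$ this changes the form by at most $L^{-c}$ in $L^2$. For $h$ this follows from \eqref{sumdelta} and rigidity, and the Gaussian field satisfies the same bounds. Cut the multiplier of $U''$ in the same way. Lemma~\ref{gauss} now gives $\cN^\chi-\cN\simeq\nabla^*(\psi U'')$ up to a constant, and testing against $W=1$ shows that the constant is negligible. Since the multiplier is $O(\ell|k|)$, we have $L^{-2}\la\psi,U''\ra\simeq0$. The proposition follows with $U=U'+U''$. \qed

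\subsection{Moving the cutoff}
Below the cutoff, $\cN$ has kernel $\mathsf n(k,k')=-2\pi\Re(\bar\omega\,\sk\sk')$. Put $\beta(k)=\mathsf n(k,-k)/|\sk|^2$. For $\lambda=L^{1+o(1)}$, let $V_\lambda$ be the image of $h$ under the multiplier $\beta(k)\bigl(\vartheta(\ell|\sk|)^2-\vartheta(\lambda|\sk|)^2\bigr)$. Set $U_\lambda=U+\frac12+V_\lambda$. Let $\cR_\lambda(\psi)\in\cP$ be $\cN(\psi)$ minus the Gaussian divergence of $\psi V_\lambda$. Then $\|U_\lambda\|_{L^p}\lesssim\sqrt{\log L}$ and
\begin{equation}\label{drift}
\cB(\psi)\simeq\nabla^*\bigl(\psi(U_\lambda-1)\bigr)+\cR_\lambda(\psi).
\end{equation}
Suppose that $\psi$ has frequencies $O(1/\lambda)$. For $|k|\gg1/\lambda$ the two kernels in $\cR_\lambda$ cancel up to $O(|k||k+k'|)$. Hence \eqref{Hminus} gives
\begin{equation}\label{Rbound}
\|\cR_\lambda(\psi)\|_{-1}^2\lesssim\int|\hat\psi(k)|^2\bigl(1+\bigl|\log(\lambda|k|)\bigr|\bigr)\dx k .
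\end{equation}
If the frequencies of $\psi$ are $o(1/\lambda)$, then also
\begin{equation}\label{avgU}
L^{-2}\la\psi,U_\lambda-\tfrac12\ra\simeq0 .
\end{equation}

\section{Linear response}\label{secLR}
From now on, functions evaluated at time $\tau$ are translated by $\mathbf c\tau$. We write $\avg$ for a normalized integral.

\subsection{A priori bounds}
Let $g=g_0(\cdot/r)$, where $g_0$ is a fixed band-limited Schwartz function and $\exp(s^{0.9})\le r\le N^{1/50}$.

\begin{lem}\label{apriori}
Let $t_0\le r^2$, and let $\avg$ be over $t\in[0,t_0]$.
\begin{itemize}
\item[(i)] $\E(\phi_{t_0}(g)-\phi_0(g))^2\lesssim st_0\|g\|^2$ and $\avg\|\E[\Gamma_t^\top g\mid x(0)]\|^2\lesssim s\|g\|^2$.
\item[(ii)] $\avg\E\la g,\Gamma_tg\ra=\|g\|^2\bigl(1+O(\sqrt{st_0}/r+r^{-1/3})\bigr)$. The average mass of $\Gamma_t(v,\cdot)$ at distance more than $Cr$ from $v-\mathbf ct$ is $O(\sqrt{st_0}/r+r^{-1/3})$.
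\item[(iii)] If $t_0\le N^{1/50}$, there is $A(t)$ with $\avg A\lessapprox1$ such that, for vector fields $\Xi$ at time $0$,
\[
\|\Gamma_t\Xi\|^2\le\E\sum_{v,u}\Gamma_t(v,u)\,\Xi_u^2\le A(t)\,\|\Xi\|_{(p)}^2 .
\]
\end{itemize}
\end{lem}
\begin{proof}
Take $L=r$. By \eqref{drift}, \eqref{Rbound} and Lemma~\ref{gauss}, $\cB(g)=\nabla^*\Xi+X$ with $\|\Xi\|\lesssim\sqrt s\,\|g\|$ and $\|X\|\le1$. Let $u_t=\E[\phi_t(g)\mid x(0)]-\phi_0(g)$. From \eqref{master} and It\^o's formula,
\[
\tfrac{\dx}{\dx t}\|u_t\|^2=-\|\nabla u_t\|^2+2\,\cB(g)(u_t).
\]
Hence $\|u_t\|^2+\int_0^t\|\nabla u\|^2\lesssim st\|g\|^2$, and (i) follows from the Clark--Ocone formula. Restoring the level means of $g$ costs only $O(r^4/N)$ in the second bound of (i), since the sum of a level is a Brownian motion of variance $N$.

By \eqref{stein}, $\E\la\nabla u_t,g\ra$ equals $-\E[u_t\phi(\cL g)]$ up to a small error, and $\|\phi(\cL g)\|\lesssim1$. This gives the first claim of (ii). By translation invariance, $\E\la g,\Gamma_tg\ra/\|g\|^2$ is the mean of the normalized autocorrelation of $g$, evaluated at the displacement $u-v+\mathbf ct$. That function is at most $1$, and at most $\frac12$ beyond distance $Cr$. The second claim follows.

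For (iii) take $r=N^{1/50}$. Split $\E[\sum_v\Gamma_t(v,u)\mid x(0)]=\rho(u)+\rho'(u)$ according to whether the displacement is at most $Cr$. By stationarity $\E\rho\le1$. By (i) with a wide nonnegative bump, $\avg\E\rho^2\lesssim s$. So $\avg\|\rho\|_{L^{1+\eps}}\lessapprox1$, and H\"older's inequality on each unit interval handles $\rho$. By (ii), $\avg\E\rho'\le N^{-1/200}$, while $\rho'\le N^2$. On each unit interval $\sum\Xi_u^2$ exceeds $N^{1/400}$ times its $L^{p/2}$ norm with probability at most $N^{-p/800}$. This handles $\rho'$.
\end{proof}

\subsection{Slow functions have smooth gradients}
Let $\cS=\nabla^*\nabla$ now denote the Neumann operator of the Gibbs law on a slab with between $N^{1/10}$ and $3N$ levels. This law is log-concave.

\begin{lem}\label{hardy}
Let $F$ be in the domain of $\cS$ and $\xi=\nabla F$. Then $\sum_v\|\nabla\xi_v\|^2\le\|\cS F\|^2$. Moreover, on an event $\Omega$ of probability $1-O(N^{-A})$ that does not depend on $F$,
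\[
\E\Bigl[\mathbf 1_\Omega\sum_{uv}(\xi_u-\xi_v)^2\Bigr]\le s^C\|\cS F\|^2,
\]
where the sum is over the edges in the middle half of the slab.
\end{lem}
\begin{proof}
The first claim is (A3), which also gives $\xi_u=\xi_v$ on the face $x_u=x_v$. Given all other particles, $x_v$ is uniform on an interval $I_v$, and $|I_v|\prec1$. Call an edge \emph{short} if it joins some $v$ to an endpoint $u$ of $I_v$. For such an edge, $\xi_v-\xi_u$ vanishes when $x_v$ reaches that endpoint. The one-dimensional Poincar\'e inequality bounds $\E[(\xi_v-\xi_u)^2/|I_v|^2]$ by $\E(\partial_v\xi_v-\partial_v\xi_u)^2$. So the claim holds for the short edges. It suffices to join the ends of every other edge by a path of at most $s^C$ short edges.

Consider two adjacent increasing chains $a_n=x^n_{i+n}$ and $b_n=x^n_{i+n+1}$. The right neighbours of $a_n$ are $a_{n+1}$ and $b_{n-1}$, and these are also the left neighbours of $b_n$. If $a_{n+1}<b_{n-1}$, the edges $a_na_{n+1}$ and $b_{n-1}b_n$ are short. Otherwise $a_nb_{n-1}$ is short. We must therefore exclude long runs on which $a_{n+1}<b_{n-1}$. The remaining edges are treated by reflection.

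Take $m=\lceil s^5\rceil$ consecutive particles $a_n$ and condition on all others. They are uniform order statistics, conditioned on $a_n\le b_{n-1}$ and on some lower bounds. By (A5), dropping the lower bounds only increases the probability of a run. Let $\pi_j$ be the probability, for unconditioned order statistics, that $a_n\le b_{n-1+j}$ for all these $n$. The probability of a run is at most $\pi_{-1}/\pi_0$. By (A5), $\pi_{j-1}/\pi_j$ is nondecreasing in $j$, and clearly $\pi_{m+1}=1$. By (A2), the $b_n$ and the two endpoints lie within $O(s^2)$ of a straight line, while the middle order statistic fluctuates on the scale $\sqrt m$. So $\pi_0\le\frac23$, and
\[
\pi_{-1}/\pi_0\le\pi_0^{1/(m+1)}\le1-c/m .
\]
Disjoint stretches are conditionally independent. Hence there is no run of length $s^{13}$, outside an event of probability $O(N^{-A})$.
\end{proof}

\subsection{Decorrelation in space}
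Fix a real $g_0$ whose Fourier transform is smooth and compactly supported away from $k_1=0$. Given $\lambda$, put
\[
t_0=\lambda^2,\qquad r=M\lambda,\qquad R=M^{50}\lambda,\qquad g=g_0(\cdot/r),\qquad g_b=g(\cdot-b).
\]

\begin{lem}\label{decor}
Let $X_b=X\bigl(r^{-2}\phi_0(g_b),r^{-2}\phi_{-t_0}(g_b)\bigr)$, where $X$ has Lipschitz constant $O(M^3)$. If $B$ is a square of side $R$, then $\Var(\avg_{b\in B}X_b)\to0$.
\end{lem}
\begin{proof}
Let $H$ be the conditional expectation of $\avg X_b$ given the configuration at time $-t_0-t_1$. We choose $t_1\in[0,t_0]$ so that the time averaged bounds of Lemma~\ref{apriori} used below hold at the times $t_1$ and $t_0+t_1$.

Since $\Gamma\ge0$, the Clark--Ocone integrand of $\avg X_b$ is dominated by $M^3$ times the integrands associated with a bump of height $R^{-2}$ and width $R$. By Lemma~\ref{apriori}(i), $\E(\avg X_b-H)^2\lesssim M^6st_0/R^2\to0$.

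To bound $\Var H$, embed the slab in a Gibbs configuration on the levels $|n|\le N$. Let $\xi=\nabla\cS^{-1}(H-\E H)$ on this larger system, so that $\Var H=\E\la\nabla H,\xi\ra$. Let $\cE(\xi)$ be the sum in Lemma~\ref{hardy}. Then $\E[\mathbf 1_\Omega\cE(\xi)]\le s^C\Var H$. On a convex fundamental domain each coordinate has variance at most $s^C$, so (A4) gives $\|\xi\|^2\le s^CN^2\Var H$. Effective resistances in an $N\times N$ cylinder are $O(s)$. Hence $\max|\xi_u|$ over the middle half has $L^2$ norm at most $s^C\sqrt{\Var H}$.

Now $\E\la\nabla H,\xi\ra$ is a sum of two terms $\avg_b\E[c_b\la r^{-2}g_b,\Gamma\xi\ra]$ with $|c_b|\lesssim M^3$. Let $r'=M^{20}\lambda$. Subtract from $\xi$ its mean over the ball of radius $Cr'$ around $b$. This costs nothing, because $\la r^{-2}g_b,1\ra\prec1/r$. By Lemma~\ref{apriori}(ii), the expected mass that $\Gamma$ carries outside this ball is $O(\sqrt s\,M^{-20})$. Its contribution is at most $s^CM^{-7}\sqrt{\Var H}$. Inside the ball use Lemma~\ref{apriori}(i) for a bump dominating $|g_b|$, and the discrete Poincar\'e inequality. On average over $b$ the ball carries a fraction $O(r'^2/R^2)$ of $\cE(\xi)$. The contribution is at most
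\[
s^CM^3\,\frac1r\,r'\,\frac{r'}R\,\sqrt{\Var H}=s^CM^{-8}\sqrt{\Var H}.
\]
Thus $\Var H\to0$.
\end{proof}

\subsection{The viscosity at scale $\lambda$}
Define
\[
D(\lambda)=\frac{\E(\phi_{t_0}(g)-\phi_0(g))^2}{2t_0\|g\|^2}=\frac{\E[\phi_{t_0}(g)(\phi_{t_0}(g)-\phi_0(g))]}{t_0\|g\|^2}.
\]
This does not depend on $L$. By \eqref{master}, \eqref{drift} and Lemma~\ref{apriori}(iii),
\begin{equation}\label{Dbound}
0\le D(\lambda)\lessapprox\sqrt{\log\lambda}.
\end{equation}

Let $L\le N^{1/100}$ and $L^{1-o(1)}\le\lambda\le L/M^{100}$. A \emph{slow field} is a product $\psi_\tau=f_\tau\fa_\tau$ of the following kind. The function $f_\tau$ is a band-limited Schwartz function rescaled by $L$, which varies in time at rate at most $s/L^2$. The factor $\fa$ is $1$, or $\exp(\I L^{-2}\phi(f_\tau))$, or a smooth Fourier multiplier of $h$ with variance $O(1)$ and frequencies between $1/L$ and $1/(M^{100}\lambda)$. In each case $\fa$ has bounded moments and $|\nabla\fa|\prec1/R$. It changes by $O(M^{-10})$ in $L^2$ over distance $R$ or, by Lemma~\ref{apriori}(i), over time $t_0$.

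Let $\Pi_\lambda$ be the spectral projection of $\cS$, on the slab $|n|\le N^{1/10}$, onto $[(M^{60}\lambda)^{-2},M^2\lambda^{-2}]$.

\begin{prop}\label{FD}
Let $w_\tau=P_{T-\tau}W$, with $W$ Lipschitz and $M^2\lambda^2\le T\le L^2$. Put $\cE=\avg\|\nabla w_\tau\|^2$ and $\cE_\lambda=\avg\|\nabla\Pi_\lambda w_\tau\|^2$, with averages over $[0,T]$. For every slow field $\psi$,
\[
\Bigl|\avg\E\bigl\la\nabla w_\tau,\psi_\tau(U_\lambda-D(\lambda))\bigr\ra\Bigr|\lessapprox L\bigl(\sqrt{s\,\cE_\lambda}+\sqrt\cE\bigr).
\]
\end{prop}
\begin{proof}
Write $\tilde U=U_\lambda-D(\lambda)$. We have $w_\tau=P_tw_{\tau+t}$, and we average this identity over $t\in[0,t_0]$. The time intervals of length $t_0$ at the ends of $[0,T]$ contribute $O(sL\sqrt\cE/M)$. So it suffices to prove that, for $F\in H^1$,
\[
I(F):=\avg_t\E\la\nabla P_tF,\psi_{-t}\tilde U\ra=\avg_t\E\la\nabla F,\Gamma_t(\psi_{-t}\tilde U)\ra
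\]
satisfies $|I(F)|\lessapprox L(\sqrt s\,\|\nabla\Pi_\lambda F\|+\|\nabla F\|)$. Here time runs over $[-t,0]$. Formulas for Lipschitz functions extend to $H^1$ by density and Lemma~\ref{apriori}(iii). Split $F$ according to the spectrum of $\cS$.

Above the band, $\avg\|\nabla P_tF\|^2\le\|F\|^2/t_0\le M^{-2}\|\nabla F\|^2$, which suffices. Inside the band use Lemma~\ref{apriori}(iii).

Below the band, $\xi=\nabla F$ satisfies $\|\cS F\|\le\|\xi\|/(M^{60}\lambda)$. Tile the plane with squares $B$ of side $R$ and centres $x_B$. Let $\xi_B$ be the average of $\xi$ against a smooth bump on $B$. Let $\fa_B$ be $\fa_0(x_B)$, smoothly truncated at $s^\eps$, and put $\Psi_B=\fa_B\xi_B$. In $\xi_v\Gamma_t(v,u)\psi_{-t}(u)\tilde U_u$ with $v\in B$, we make two replacements.
\begin{itemize}
\item We replace $\psi_{-t}(u)$ by $f_0(x_B)\fa_B$. By Lemma~\ref{apriori}(iii), all factors have moments at most $s^C$ under the weights $\Gamma_t$. By Lemma~\ref{apriori}(ii), the displacement is $O(\sqrt M\lambda)$ up to a mass $M^{-c}$. H\"older's inequality bounds the error by $o(L\|\xi\|)$.
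\item We replace $\xi_v$ by $\xi_B$. Lemma~\ref{hardy} and the discrete Poincar\'e inequality give $\E\sum_B\sum_{v\in B}(\xi_v-\xi_B)^2\le M^{-18}\|\xi\|^2$, for the squares in the middle of the slab. The other squares carry only negligible tails of $f_0$.
\end{itemize}
Lemma~\ref{hardy} also gives
\begin{equation}\label{PsiB}
\sum_BR^2\|\Psi_B\|^2\lessapprox\|\xi\|^2,\qquad\sum_BR^2\|\nabla\Psi_B\|^2\le s^CR^{-2}\|\xi\|^2 .
\end{equation}
Since $\varrho\int g_b(v)^2\dx b=\|g\|^2$, the same bound on the displacement shows that
\[
\frac1{\varrho R^2}\avg_t\sum_{v\in B}(\Gamma_t\tilde U)_v=\avg_{b\in B}Y_b-D(\lambda)+o(1)\ \text{ in }L^2,\qquad Y_b=\avg_t\frac{\la g_b,\Gamma_t(g_bU_\lambda)\ra}{\|g\|^2}.
\]

We now express $Y_b$ through linear statistics. Let $\mathfrak t$ be a smooth truncation of the identity at $Mr^2$. Apply \eqref{master} on $[-t_0,0]$ with $W=\Psi_B\,\mathfrak t(\phi_0(g_b))$ and $G=\phi(g_b)$. By \eqref{drift}, \eqref{Rbound} and Lemma~\ref{gauss},
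\[
\E\bigl[W(\phi_0(g_b)-\phi_{-t_0}(g_b))\bigr]=t_0\avg_t\E\la\nabla W,\Gamma_t(g_bU_\lambda+\Xi_b)\ra+O(t_0L^{-c}\|W\|),
\]
with $\|\Xi_b\|_{(p)}\lesssim\sqrt{\log M}\,\|g\|$. Here $\nabla W=\Psi_B\mathfrak t'g_b+\mathfrak t\nabla\Psi_B$, and $\mathfrak t'=1$ outside an event of probability $O(M^{-p})$. Using Lemma~\ref{apriori}(iii) on the remaining terms,
\[
\bigl|\E[\Psi_B(Y_b-X_b)]\bigr|\lessapprox\|\Psi_B\|+M^3\lambda\|\nabla\Psi_B\|,\qquad X_b=\frac{\mathfrak t(\phi_0(g_b))\,(\phi_0(g_b)-\phi_{-t_0}(g_b))}{t_0\|g\|^2}.
\]
We have $\E X_b=D(\lambda)+o(1)$. Truncating the second factor as well changes $X_b$ by $o(1)$ in $L^2$ and makes Lemma~\ref{decor} applicable. So $\avg_bX_b=D(\lambda)+o(1)$ in $L^2$. Summing over $B$ with \eqref{PsiB} gives $|I(F)|\lessapprox L\|\xi\|$.
\end{proof}

\section{The flow of the viscosity}\label{secRG}
Let $\mathsf K=s^{0.98}$ and $m=\lfloor s^{0.01}\rfloor$. Denote by $U^j$, $\cR^j$ and $D_j$ the averages of $U_\lambda$, $\cR_\lambda$ and $D(\lambda)$ over $\log\lambda\in[j\mathsf K,(j+1)\mathsf K]$. A point of the spectrum of $\cS$ belongs to the band of $\Pi_\lambda$ only for $\log\lambda$ in an interval of length $O(\log M)$. So the average of $\cE_\lambda$ is $O(\cE\log M/\mathsf K)$, and Proposition~\ref{FD} gives
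\begin{equation}\label{FDavg}
\bigl|\avg\E\la\nabla w_\tau,\psi_\tau(U^j-D_j)\ra\bigr|\lessapprox s^{0.01}L\sqrt\cE .
\end{equation}

\subsection{One step}
\begin{prop}\label{flow}
Uniformly for $s^{0.995}\le j\mathsf K\le s/100-(m+2)\mathsf K$,
\[
D_{j+m}^2-D_j^2=(2|\omega|^2+o(1))\,m\mathsf K .
\]
\end{prop}
\begin{proof}
Take $\log L=(j+m+2)\mathsf K$, so that all the scales used below are $L^{1+o(1)}$. Let $f=g_0(\cdot/L)$, $T=L^2/M^2$ and $W=\phi_T(f)$. Define
\[
\br{\Xi}=\|f\|^{-2}\avg_{\tau\in[0,T]}\E\la\nabla w_\tau,\Xi_\tau\ra .
\]
By Lemma~\ref{apriori}(ii) and (iii),
\begin{equation}\label{bracket}
\br f=1+O(\sqrt s/M),\qquad|\br\Xi|\lessapprox\|\Xi\|_{(p)}/L .
\end{equation}
Also $T\cE\le\E(\phi_T(f)-\phi_0(f))^2\lessapprox\sqrt s\,TL^2$, as in \eqref{Dbound}. So \eqref{FDavg} becomes
\begin{equation}\label{FDbr}
\br{f\fa U^i}=D_i\br{f\fa}+O(s^{0.27}).
\end{equation}

Let $V^i=U^{i+1}-U^i$ and $d_i=D_{i+1}-D_i$, for $j-2\le i<j+m$. The field $V^i$ is the image of $h$ under a multiplier $\beta(k)b_i(|\sk|)$. Here $0\le b_i\le1$ is supported in $\e^{-(i+2)\mathsf K}\le|\sk|\le2\e^{-i\mathsf K}$, and $\int b_i(t)\,\dx t/t=\mathsf K$. By \eqref{FDbr} with $\fa=1$,
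\begin{equation}\label{di}
\br{fV^i}=d_i+O(s^{0.27}).
\end{equation}
The supports of the $b_i$ have bounded overlap, so $\|\sum c_ifV^i\|_{(p)}\lesssim L(\mathsf K\sum c_i^2)^{1/2}$. By duality, \eqref{bracket} and \eqref{di} give
\begin{equation}\label{bessel}
\sum_id_i^2\lessapprox\mathsf K .
\end{equation}

For $i\ge j$ let $G_i$ be the centred quadratic form $\frac12\int fhV^i$. It is a superposition, of weight $L^{o(1)}$, of products of two linear statistics with test functions in $\cT$. The frequencies of $V^i$ exceed those of $f$ by a factor $\e^{\mathsf K}$. Hence $\nabla G_i=fV^i$ up to a relative error $O(\e^{-\mathsf K})$.

Apply \eqref{master} to $G_i$ and divide by $T\|f\|^2$. The left side is $O(M^2\e^{-\mathsf K})$. On the right use \eqref{drift} with $U^{i-2}$. The It\^o term and the term from the product rule combine to $\sum_v\partial_v^2G_i\,(U^{i-2}_v-\frac12)$, with the second derivative acting on the coefficients only. As a function of $v$ this coefficient has the frequencies of $f$, so the sum is negligible by \eqref{avgU}. We get
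\begin{equation}\label{eqG}
\br{fV^iU^{i-2}}+\|f\|^{-2}\avg\E[w_\tau P_i]=o(1),\qquad P_i=\cR^{i-2}(\nabla G_i),
\end{equation}
where $\cR^{i-2}$ is extended linearly to the random function $\nabla G_i$. The cubic polynomial $P_i$ has a third chaos component $P_i^{(3)}$ and a first chaos component $P_i^{(1)}$.

In $P_i^{(3)}$ one argument is a spectator, lying in the support of $b_i$. Drop it from the denominator of the $\|\cdot\|_{-1}$ norm and apply \eqref{Rbound}, in which the logarithm is $O(\mathsf K)$. Before symmetrization, the kernels for different $i$ have bounded overlap in the spectator. Therefore $\|\sum_iP_i^{(3)}\|_{-1}^2\lesssim m\mathsf K^2L^2$. By Lemma~\ref{gauss} and \eqref{bracket}, the total contribution of these components to \eqref{eqG} is $\lessapprox\sqrt m\,\mathsf K$.

Only frequencies $O(\e^{-i\mathsf K})$ enter $P_i^{(1)}$, and there $\cR^{i-2}$ has the kernel $\mathsf n$. If $k+k'+k''=0$, then
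\[
|\sk''|^2\mathsf n(k,k')+|\sk|^2\mathsf n(k',k'')+|\sk'|^2\mathsf n(k'',k)=-2\pi\Re\bigl(\bar\omega\,\sk\sk'\sk''\,\overline{(\sk+\sk'+\sk'')}\bigr)=0 .
\]
This is the identity that makes the free field invariant for the AKPZ equation. It implies $\E[\phi(f')P_i^{(1)}]=-\E[\cN(f')G_i]$ for the Gaussian field and every $f'$. Up to a relative error $O(\e^{-\mathsf K})$,
\[
\E[\cN(f')G_i]=\varrho\int ff'\cdot\int\beta(k)^2\,b_i(|\sk|)\,\frac{\varrho}{|\sk|^2}\,\frac{\dx k}{(2\pi)^2}=|\omega|^2\mathsf K\,\varrho\int ff' .
\]
Here we used $\beta=2\pi|\omega|\cos(2\arg\sk-\arg\omega)$ and $\dx k=2\,\dx^2\sk$. So $P_i^{(1)}$ is $|\omega|^2\mathsf K\,\phi(\cL f)$ up to a negligible term. By \eqref{stein} it contributes $-|\omega|^2\mathsf K\br f$ to \eqref{eqG}.

Finally, \eqref{FDbr} with $\fa=V^i/\sqrt{\mathsf K}$, together with \eqref{di} and \eqref{Dbound}, gives $\br{fV^iU^{i-2}}=D_{i-2}d_i+O(s^{0.78})$. Summing \eqref{eqG} over $j\le i<j+m$,
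\[
\sum_iD_{i-2}\,d_i=(|\omega|^2+o(1))\,m\mathsf K .
\]
The left side equals $\frac12(D_{j+m}^2-D_j^2)+O(\sum d_i^2)$, and \eqref{bessel} completes the proof.
\end{proof}

\subsection{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{secproof}
Now let $L=N^a$ and $j=\lfloor\log L/\mathsf K\rfloor-3$. Iterate Proposition~\ref{flow}, starting from an index $j_0\equiv j\pmod m$ with $j_0\mathsf K\sim s^{0.995}$. By \eqref{Dbound}, $D_{j_0}^2=o(s)$. Hence
\begin{equation}\label{Dnu}
D_j=(1+o(1))\,|\omega|\sqrt{2\log L}=(1+o(1))\,\nu_L .
\end{equation}
For $f$ of the form $f_L$, \eqref{drift}, \eqref{Rbound} and Lemma~\ref{gauss} give, up to negligible terms,
\begin{equation}\label{final}
\cB(f)=\nabla^*\bigl(f(U^j-1)+\Xi\bigr),\qquad\|\Xi\|_{(p)}\lesssim s^{0.49}\|f\| .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Define $\br\cdot$ as before, with $T=t$ and with the function $f(\cdot/L)$. By \eqref{master} and \eqref{final}, the left side of the theorem divided by $2t\|f_L\|^2$ is $\br{f(\cdot/L)U^j}+O(s^{0.49+O(\eps)})$. By \eqref{FDbr} and Lemma~\ref{apriori}(ii), this is $(1+o(1))D_j$. Since $2\|f_L\|^2=\pi^{-1}\int f_L^2$, the claim follows from \eqref{Dnu}.
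\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Fix $0<t_1<\dots<t_n$ and real test functions $f^0,\dots,f^n$. Put $T_i=t_iL^2/\nu_L$ and $T=T_1$. Let
\[
W=\E\Bigl[\prod_{i\ge1}\e^{\I\phi_{T_i}(f^i_L)}\Bigm|x(T)\Bigr],\qquad f_\tau=\e^{\tau D_j\cL}f^0_L,\qquad G_\tau=\e^{\I\phi_\tau(f_\tau)} .
\]
Note that $T\|f_\tau\|^2\asymp s^{-1/2}$ and $T\cE\le1$. By \eqref{master} and \eqref{final}, up to negligible terms,
\begin{multline*}
\frac{\dx}{\dx\tau}\E[w_\tau G_\tau]=\I D_j\,\E[w_\tau G_\tau\phi(\cL f_\tau)]+\E\bigl\la\nabla w_\tau,\I G_\tau(f_\tau U^j+\Xi)\bigr\ra\\
-\E\bigl[w_\tau G_\tau\la f_\tau,f_\tau(U^j-\tfrac12)+\Xi\ra\bigr].
\end{multline*}
By \eqref{avgU} and \eqref{final}, the last term integrates to $O(s^{-0.01})$. Since $\Gamma\ge0$, we have
\[
|\nabla w_\tau|\le\sum_i\E\bigl[\Gamma_{T_i-\tau}^\top|f^i_L|\bigm|x(\tau)\bigr]
\]
componentwise. So Lemma~\ref{apriori}(iii) shows that $\Xi$ contributes $s^{-0.01+O(\eps)}$ to the integral of the second term. By \eqref{FDavg} we may replace $U^j$ by $D_j$, at an integrated cost $\lessapprox s^{0.01}T\sqrt\cE/L\lesssim s^{-0.24}$. Lastly, \eqref{stein} gives, up to a negligible error,
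\[
\E\la\nabla w_\tau,\I G_\tau f_\tau\ra=\E\bigl[w_\tau G_\tau\bigl(\|f_\tau\|^2-\I\phi(\cL f_\tau)\bigr)\bigr].
\]
The terms containing $\phi(\cL f_\tau)$ cancel. Thus $\E[w_\tau G_\tau]$ solves $y'=D_j\|f_\tau\|^2y$, up to an error whose integral is $o(1)$ on each of a fine family of subintervals. By \eqref{Dnu},
\[
\E\bigl[W\e^{\I\phi_0(f^0_L)}\bigr]=\exp\Bigl(-\varrho\int_0^{t_1}\!\!\int(\e^{t\cL}f^0)^2\,\dx t\Bigr)\,\E\bigl[W\e^{\I\phi_T((\e^{t_1\cL}f^0)_L)}\bigr]+o(1).
\]
This removes one time from the joint characteristic function. The stationary solution of the limit equation is reversible, and it satisfies the same recursion exactly. After $n$ steps we are left with a single time, where \eqref{stein} gives the Gaussian characteristic function with covariance $\varrho(-\cL)^{-1}$.
\end{proof}

\appendix
\section{Quoted results}
\begin{itemize}
\item[(A1)] The Skorokhod map in a time-dependent interval is continuous for the uniform norm. It is increasing in the starting point and in both walls~\cite{BKR09}. Circular Dyson Brownian motion is increasing in its starting point, as its drift is cooperative.
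\item[(A2)] The number of CUE eigenvalues in an arc containing on average $b$ of them is a sum of independent Bernoulli variables~\cite{HKPV06}, with variance $O(\log(2+b))$. Bernstein's inequality therefore applies to it.
\item[(A3)] Let $\cS$ be the Neumann operator of a log-concave density on a convex domain, possibly taken modulo a translation. If $F$ is in its domain, then $F\in H^2$, its normal derivative vanishes on the boundary, and $\E\sum_{u,v}(\partial_u\partial_vF)^2\le\E(\cS F)^2$. See~\cite[Ch.~3]{Gri85} and~\cite{DPL15}.
\item[(A4)] The Poincar\'e constant of a log-concave measure is at most a universal constant times the trace of its covariance matrix~\cite{KLS95}.
\item[(A5)] A Poisson bridge conditioned to stay between two paths is stochastically increasing in these paths and in its endpoints. This is the usual monotone coupling of non-crossing bridges; see~\cite{CH14} for the argument.
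\end{itemize}

\begin{thebibliography}{99}
\bibitem{ABK24} S.~Armstrong, A.~Bou-Rabee, and T.~Kuusi, \emph{Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift}, arXiv:2404.01115 (2024).
\bibitem{BCF18} A.~Borodin, I.~Corwin, and P.L.~Ferrari, \emph{Anisotropic $(2+1)$d growth and Gaussian limits of $q$-Whittaker processes}, Probab. Theory Relat. Fields \textbf{172} (2018).
\bibitem{BCT17} A.~Borodin, I.~Corwin, and F.L.~Toninelli, \emph{Stochastic heat equation limit of a $(2+1)$d growth model}, Comm. Math. Phys. \textbf{350} (2017).
\bibitem{BF14} A.~Borodin and P.L.~Ferrari, \emph{Anisotropic growth of random surfaces in $2+1$ dimensions}, Comm. Math. Phys. \textbf{325} (2014).
\bibitem{Bou09} C.~Boutillier, \emph{The bead model and limit behaviors of dimer models}, Ann. Probab. \textbf{37} (2009).
\bibitem{BKR09} K.~Burdzy, W.~Kang, and K.~Ramanan, \emph{The Skorokhod problem in a time-dependent interval}, Stoch. Process. Appl. \textbf{119} (2009).
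\bibitem{CET23a} G.~Cannizzaro, D.~Erhard, and F.~Toninelli, \emph{The stationary AKPZ equation: logarithmic superdiffusivity}, Comm. Pure Appl. Math. \textbf{76} (2023).
\bibitem{CET23b} G.~Cannizzaro, D.~Erhard, and F.~Toninelli, \emph{Weak coupling limit of the anisotropic KPZ equation}, Duke Math. J. \textbf{172} (2023).
\bibitem{CGT26} G.~Cannizzaro, H.~Giles, and F.~Toninelli, \emph{The dynamical bead model}, arXiv:2610.25348 (2026).
\bibitem{CKM26} G.~Cannizzaro, T.~Klose, and Q.~Moulard, \emph{Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension}, arXiv:2601.05945 (2026).
\bibitem{CMT25} G.~Cannizzaro, Q.~Moulard, and F.~Toninelli, \emph{Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension}, arXiv:2501.00344 (2025).
\bibitem{CH14} I.~Corwin and A.~Hammond, \emph{Brownian Gibbs property for Airy line ensembles}, Invent. Math. \textbf{195} (2014).
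\bibitem{DPL15} G.~Da~Prato and A.~Lunardi, \emph{Maximal Sobolev regularity in Neumann problems for gradient systems in infinite dimensional domains}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{51} (2015).
\bibitem{FF14} P.L.~Ferrari and R.~Frings, \emph{Perturbed GUE minor process and Warren's process with drifts}, J. Stat. Phys. \textbf{154} (2014); arXiv:1212.5534.
\bibitem{GJ14} P.~Gon\c calves and M.~Jara, \emph{Nonlinear fluctuations of weakly asymmetric interacting particle systems}, Arch. Ration. Mech. Anal. \textbf{212} (2014).
\bibitem{GS15} V.~Gorin and M.~Shkolnikov, \emph{Limits of multilevel TASEP and similar processes}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{51} (2015).
\bibitem{Gri85} P.~Grisvard, \emph{Elliptic Problems in Nonsmooth Domains}, Pitman, 1985.
\bibitem{HKPV06} J.B.~Hough, M.~Krishnapur, Y.~Peres, and B.~Vir\'ag, \emph{Determinantal processes and independence}, Probab. Surv. \textbf{3} (2006).
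\bibitem{KLS95} R.~Kannan, L.~Lov\'asz, and M.~Simonovits, \emph{Isoperimetric problems for convex bodies and a localization lemma}, Discrete Comput. Geom. \textbf{13} (1995).
\bibitem{LY97} C.~Landim and H.-T.~Yau, \emph{Fluctuation-dissipation equation of asymmetric simple exclusion processes}, Probab. Theory Relat. Fields \textbf{108} (1997).
\bibitem{MOW09} A.P.~Metcalfe, N.~O'Connell, and J.~Warren, \emph{Interlaced processes on the circle}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{45} (2009).
\bibitem{Mou26} Q.~Moulard, \emph{Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process}, arXiv:2610.18847 (2026).
\bibitem{NS97} A.~Naddaf and T.~Spencer, \emph{On homogenization and scaling limit of some gradient perturbations of a massless free field}, Comm. Math. Phys. \textbf{183} (1997).
\bibitem{NV21} J.~Najnudel and B.~Vir\'ag, \emph{The bead process for beta ensembles}, Probab. Theory Relat. Fields \textbf{179} (2021).
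\bibitem{Nas58} J.~Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. \textbf{80} (1958).
\bibitem{New80} C.M.~Newman, \emph{Normal fluctuations and the FKG inequalities}, Comm. Math. Phys. \textbf{74} (1980).
\bibitem{Ton17} F.L.~Toninelli, \emph{A $(2+1)$-dimensional growth process with explicit stationary measures}, Ann. Probab. \textbf{45} (2017).
\bibitem{Ton18} F.L.~Toninelli, \emph{$(2+1)$-dimensional interface dynamics: mixing time, hydrodynamic limit and anisotropic KPZ growth}, Proc. ICM 2018; arXiv:1711.05571.
\bibitem{War07} J.~Warren, \emph{Dyson's Brownian motions, intertwining and interlacing}, Electron. J. Probab. \textbf{12} (2007).
\bibitem{Wol91} D.E.~Wolf, \emph{Kinetic roughening of vicinal surfaces}, Phys. Rev. Lett. \textbf{67} (1991).
\end{thebibliography}

\end{document}
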